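\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\G{{\mathbb G}}
\def\la{\lambda}
\def\eps{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Infinity-harmonic functions on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that infinity-harmonic functions on Heisenberg groups, and more generally on H-type groups and contact manifolds, have a H\"older continuous horizontal gradient. This does not extend to all Carnot groups: on the Engel group we give an explicit infinity-harmonic function which fails to be differentiable.
\end{abstract}

\maketitle

\section{Introduction}

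\subsection{Carnot groups}
Throughout, $\G$ is a connected, simply connected Lie group with a stratified Lie algebra $V_1\oplus\dots\oplus V_k$. The integer $k$ is its step, $e$ is its identity and $\delta_\rho$ are its dilations. We fix a basis $X_1,\dots,X_m$ of $V_1$, regarded as orthonormal left-invariant vector fields, and we set
$$
Xu=(X_iu)_i,\qquad X^2u=(X_iX_ju)_{i,j},\qquad \Delta=\sum_iX_i^2 .
$$
The Carnot--Carath\'eodory distance $d$ is the infimum of the lengths of admissible paths, that is, of paths tangent to the span of the $X_i$. We write $|w|=d(e,w)$ and $\tau_wu(g)=u(gw)$, and $B(g,r)$ denotes an open ball. A continuous function satisfies $|Xu|\le a$ weakly in an open set if and only if it is $a$-Lipschitz along the admissible paths contained in that set.

Let $x(w)\in\R^m$ be the first-layer exponential coordinates of $w$. A function $u$ is \emph{differentiable} at $g$, in the sense of Pansu, if there is $a\in\R^m$ such that $u(gw)=u(g)+\langle a,x(w)\rangle+o(|w|)$.

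\subsection{H-type groups and contact manifolds}\label{htype}
A group of step two can be written as $\R^m\times\R^n$ with the law
$$
(x,t)(x',t')=\big(x+x',\,t+t'+\tfrac12[x,x']\big),
$$
where $[\cdot,\cdot]$ is skew-symmetric and bilinear with values in $\R^n$. The left-invariant fields and their right-invariant counterparts are
$$
X_i=\partial_{x_i}+\tfrac12[x,e_i]\cdot\partial_t,\qquad \widetilde X_i=\partial_{x_i}-\tfrac12[x,e_i]\cdot\partial_t .
$$
For $\la\in\R^n$, define the skew-symmetric matrix $J_\la$ by $\langle J_\la x,y\rangle=\langle\la,[x,y]\rangle$. The group is of \emph{H-type} if $J_\la^2=-|\la|^2{\rm Id}$. We call it a \emph{Heisenberg group} if $n=1$ and $J_1$ is invertible, so that any inner product on the first layer is allowed. In both cases there is $\Lambda\ge1$ such that, for all $x$, $\omega$ and $\la\neq0$,
\begin{equation}\label{clifford}
\Lambda^{-1}|\la||x|\le|J_\la x|\le\Lambda|\la||x|,\qquad
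J_\omega J_\la^{-1}+J_\la^{-1}J_\omega=\frac{2\langle\omega,\la\rangle}{|\la|^2}\,{\rm Id}.
\end{equation}

By a \emph{contact manifold} we mean a connected manifold of dimension $m+1$ with a smooth contact distribution and a smooth metric on that distribution. There $X_1,\dots,X_m$ stands for a local orthonormal frame, and $d$ is defined as above.

\subsection{Infinity-harmonic functions}
A continuous function $u$ on an open set $\Omega$ is \emph{infinity-harmonic} if both $u$ and $-u$ compare with cones. For $u$ this means that whenever $W\Subset\Omega$ is open, $g_0\notin W$, $a\ge0$ and $b\in\R$,
$$
u\le b+a\,d(g_0,\cdot)\ \hbox{ on }\partial W\quad\Longrightarrow\quad u\le b+a\,d(g_0,\cdot)\ \hbox{ in }W .
$$
These are the absolutely minimizing Lipschitz functions of Aronsson \cite{aronsson}; see \cite{ceg,pssw}. On a Carnot group they are also the viscosity solutions of
$$
\sum_{i,j}X_iu\,X_ju\,X_iX_ju=0 .
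$$
For this equivalence and for the Dirichlet problem we refer to \cite{jensen,ceg} in $\R^m$, and to \cite{bieske,bc,wang,dmv} on groups.

In the plane, Savin \cite{savin} showed that infinity-harmonic functions are $C^1$, and Evans and Savin \cite{evanssavin} that they are $C^{1,\alpha}$. Evans and Smart \cite{evanssmart} obtained differentiability at every point in all dimensions, and the $C^{1,\alpha}$ estimate in all dimensions is the result of the recent preprint \cite{openai}. The precise statement is as follows.

\begin{thm}[\cite{evanssavin} for $m=2$, \cite{openai} for $m\ge3$]\label{euclid}
There are $\alpha_m\in(0,1/3]$ and $C_m$ such that every bounded infinity-harmonic function $h$ in the unit ball $B_1$ of $\R^m$ satisfies
$$
\|\nabla h\|_{L^\infty(B_{1/2})}+[\nabla h]_{C^{\alpha_m}(B_{1/2})}\le C_m\osc_{B_1}h .
$$
\end{thm}

On a noncommutative Carnot group, comparison with cones gives Lipschitz continuity for $d$, hence differentiability almost everywhere by Pansu's theorem. To our knowledge, differentiability at every point and continuity of $Xu$ were open, even on the first Heisenberg group. For the $q$-Laplacian with $q<\infty$, the H\"older continuity of $Xu$ is proved in \cite{zhong,mz} on Heisenberg groups and in \cite{cm} in step two. Those estimates depend on $q$ and do not cover the limiting case.

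\subsection{Main results and structure of the paper}
In \cite{gs}, Gallagher and Sire prove that bounded Besov functions on a group of polynomial growth form an algebra. Their argument rests on measuring smoothness by the first differences $\tau_wu-u$ (see also \cite{saloffcoste}). These can be estimated along admissible paths, and they behave well under nonlinear operations.

We state our main estimate for infinity-harmonic functions in terms of the same differences. For general $w$, first differences cannot detect more than one derivative, but for central $w$ they can detect two. Moreover $\tau_wu$ is then a solution whenever $u$ is. Our first theorem says that central differences have the best possible decay.

\begin{theo}\label{main}
Let $\G$ be an H-type group or a Heisenberg group, and let $u$ be bounded and infinity-harmonic in $B(g,R)$. For every central $w$ with $|w|\le R/4$,
\begin{equation}\label{central}
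\|\tau_wu-u\|_{L^\infty(B(g,R/2))}\lesssim\Big(\frac{|w|}R\Big)^2\osc_{B(g,R)}u .
\end{equation}
Moreover $u$ is differentiable at every point of $B(g,R)$.
\end{theo}

\begin{remark}
Estimate \eqref{central} says that $\partial_tu$ is locally bounded, so that $u$ is locally Lipschitz for the Euclidean distance. The solution $u(x,t)=t_1$ shows that the exponent $2$ is optimal.
\end{remark}

By \eqref{central}, at small scales $u$ is close to a function of $x$ alone. This allows us to transfer Theorem \ref{euclid} to the group, and then from the group to manifolds.

\begin{theo}\label{mainholder}
Under the assumptions of Theorem {\rm\ref{main}}, and with $\alpha=\alpha_m/21$, one has for all $g_1,g_2\in B(g,R/2)$
$$
|Xu(g_1)-Xu(g_2)|\lesssim\frac{d(g_1,g_2)^\alpha}{R^{1+\alpha}}\osc_{B(g,R)}u .
$$

\noindent On a contact manifold of dimension $m+1$, the horizontal gradient of every infinity-harmonic function is locally H\"older continuous for $d$, with exponent $\alpha/21$.
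\end{theo}

In the language of \cite{gs}, $Xu$ is locally in $B^\alpha_{\infty,\infty}(\G)$. Letting $R\to\infty$ gives a Liouville theorem: an infinity-harmonic function on all of $\G$ with at most linear growth has the form $b+\langle a,x\rangle$. These conclusions can fail as soon as the step is three.

\begin{theo}\label{mainengel}
Let $\G$ be a Carnot group with a surjective graded homomorphism onto the Engel group, for instance a free group of step at least three. There is a $1$-Lipschitz infinity-harmonic function on $\G$, homogeneous of degree one, which is not differentiable at $e$ and whose horizontal gradient has no limit at $e$.
\end{theo}

For two generators the picture is complete.

\begin{cor}\label{ranktwo}
Let $\G$ be a Carnot group with $m=2$. If its step is at most two, all infinity-harmonic functions have a locally H\"older continuous horizontal gradient. Otherwise some of them are not everywhere differentiable.
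\end{cor}

\begin{remark}
The preprint \cite{openai} is used only in Theorem {\rm\ref{mainholder}} and its consequences, and only when $m\ge3$. Our proof needs \eqref{clifford}, and we do not decide the question for the remaining groups of step two, such as the product of a Heisenberg group with a line.
\end{remark}

Section \ref{tools} contains two preliminary results. Theorems \ref{main} and \ref{mainholder} are proved in Sections \ref{proofmain} and \ref{proofholder}, and the Engel group is treated in Section \ref{engel}.

The notation $A\lesssim B$ means $A\le CB$. On groups $C$ depends only on $m$, $n$ and $\Lambda$, unless stated otherwise.

\section{Comparison with cones, and approximation}\label{tools}

\subsection{A stability estimate}
Let $\Omega$ be a relatively compact open set in a manifold with a Carnot--Carath\'eodory distance $d$. If $d(g,\partial\Omega)>r$, we denote by $u_r^+(g)$ and $u^-_r(g)$ the maximum and the minimum of $u$ on $\overline B(g,r)$. If $u$ is infinity-harmonic, comparison with a cone on the punctured ball gives
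\begin{equation}\label{cone}
u(g')\le u(g)+\frac{u_r^+(g)-u(g)}r\,d(g,g')\qquad\hbox{for }g'\in\overline B(g,r).
\end{equation}
In particular, a solution in $B(g,R)$ is Lipschitz in $B(g,R/4)$ with constant $2R^{-1}\osc u$. Applying \eqref{cone} to $\pm u$ also gives
\begin{equation}\label{convex}
2u_r^+\le u^+_{2r}+u\quad\hbox{and}\quad2u_r^-\ge u^-_{2r}+u\qquad\hbox{where }d(\cdot,\partial\Omega)>2r .
\end{equation}

The next lemma is a quantitative comparison principle. It combines the finite difference argument of Armstrong and Smart \cite{as1} with the known device of modifying a solution where its slope is small \cite{cgw,pssw,as2}. See \cite{bcr} for a similar use in $\R^m$.

\begin{lem}\label{stability}
For every $K\ge1$ there are $\eps_0,C>0$, depending only on $K$, such that the following holds for $0<\eps\le\eps_0$. Let $d,d'$ be two Carnot--Carath\'eodory distances, and let $u,v,\psi$ be continuous on $\overline\Omega$. Assume that
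\begin{itemize}
\item $d(\cdot,\partial\Omega)\le K$ on $\Omega$, and $|d-d'|\le\eps^5$ on $\overline\Omega\times\overline\Omega$;
\item $u$ and $v$ are bounded by $K$, are $K$-Lipschitz and satisfy \eqref{convex}, for $d$ and for $d'$ respectively;
\item $|\psi(g)-\psi(g')|\le\eps^5$ whenever $d(g,g')\le\eps$.
\end{itemize}
If $|u-v|\le\psi$ on $\partial\Omega$, then $|u-v|\le\psi+C\eps$ in $\Omega$.
\end{lem}

\begin{proof}
Since we may change the signs of $u$ and $v$, it suffices to bound $u-v$ from above. Let $O$ and $O'$ be the subsets of $\Omega$ where $d(\cdot,\partial\Omega)$ exceeds $4\eps$ and $3\eps$ respectively. On $\Omega\setminus O$ the conclusion follows from the assumptions. For $f$ bounded on $O'$ and $g\in O$, set
$$
S^+f(g)=\sup_{\overline B(g,\eps)}f-f(g),\qquad S^-f(g)=f(g)-\inf_{\overline B(g,\eps)}f ,
$$
the balls being those of $d$.

Let $f=u_\eps^+$. By \eqref{convex}, on $O$,
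$$
S^-f\le u^+_\eps-u\le u_{2\eps}^+-u_\eps^+=S^+f .
$$
The function $v_\eps^-$, defined with $d'$, satisfies the reverse inequality for the balls of $d'$, and it is $K$-Lipschitz for $d'$. A $d$-ball of radius $\eps$ lies between the $d'$-balls of radii $\eps\pm\eps^5$. Hence $f_1=v_\eps^-+\psi$ satisfies
\begin{equation}\label{super}
S^+f_1-S^-f_1\le(2K+2)\eps^5\quad\hbox{on }O .
\end{equation}

We now modify $f$ on $F=\{g\in O:S^+f(g)<\eps^2\}$. For $g\in O'$ let
$$
\hat f(g)=\sup\big(f(g_j)-j\eps^2\big),
$$
the supremum being over chains $g=g_0,\dots,g_j$, $j\geq 0$, with steps of length at most $\eps$, such that $g_0,\dots,g_{j-1}\in F$ and $g_j\notin F$. Thus $\hat f=f$ outside $F$. A step issued from $F$ changes $f$ by less than $\eps^2$, and one can leave $F$ in at most $K/\eps$ steps. Therefore $f-2K\eps\le\hat f\le f$. We claim that
\begin{equation}\label{patched}
S^+\hat f\ge\max(\eps^2,S^-\hat f)\quad\hbox{on }O .
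\end{equation}
Let $g\in O$ and $d(g,g')\le\eps$. If $g'\in F$, then $\hat f(g')\ge\hat f(g)-\eps^2$. If $g'\notin F$, then $\hat f(g')=f(g')\ge\hat f(g)-S^-f(g)$. So
$$
S^-\hat f(g)\le\max\big(\eps^2,S^+f(g)\big).
$$
If $g\in F$, the definition gives $S^+\hat f(g)=\eps^2$, and \eqref{patched} follows. If $g\notin F$, let $g'$ maximize $f$ on $\overline B(g,\eps)$. Either $g'\notin O$, or $S^+f(g')\ge S^-f(g')\ge S^+f(g)\ge\eps^2$. In both cases $g'\notin F$, so $S^+\hat f(g)\ge S^+f(g)\ge\eps^2$. This proves \eqref{patched}.

The function $\phi(s)=s+(K+2)\eps s^2$ is increasing on $[-10K,10K]$ if $\eps_0$ is small. With $f_0=\phi(\hat f)$ and $a=S^+\hat f$, we get from \eqref{patched}
\begin{equation}\label{sub}
S^+f_0-S^-f_0\ge\phi(\hat f+a)+\phi(\hat f-a)-2\phi(\hat f)\ge(2K+4)\eps^5\quad\hbox{on }O.
\end{equation}
Suppose that $f_0-f_1$ is within $\eps^5/2$ of its supremum over $O'$ at some point of $O$. At that point $S^+f_0-S^-f_0\le S^+f_1-S^-f_1+\eps^5$, which contradicts \eqref{super} and \eqref{sub}. So the supremum over $O'$ equals the supremum over $O'\setminus O$. Since $f_0-f_1$ differs from $u-v-\psi$ by at most $C\eps$, the lemma follows.
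\end{proof}

With $d=d'$, $\psi=0$ and $\eps\to0$, we recover the uniqueness of Lipschitz solutions to the Dirichlet problem.

\subsection{Approximation by smooth functions}
Let $\G$ have step two, let $\Omega$ be a ball and let $f$ be $K$-Lipschitz on $\G$. For $q\ge3$, let $v_q$ minimize
$$
\int_\Omega(1+|Xv|^2)^{q/2}
$$
among the functions $v$ such that $v-f$ belongs to the horizontal Sobolev space $W_0^{1,q}(\Omega)$. We set $v_q=f$ outside $\Omega$. In $\Omega$, the function $v_q$ solves
\begin{equation}\label{qlap}
\sum_iX_i\big((1+|Xv|^2)^{\frac{q-2}2}X_iv\big)=0 .
\end{equation}
In step two, $W^{1,q}$ weak solutions of \eqref{qlap} are $C^\infty$ \cite[Corollary 1.4]{cm}. We use this fact only qualitatively. The following lemma goes back to \cite{bdm} in the Euclidean case.

\begin{lem}\label{approx}
Along a sequence $q\to\infty$, $v_q$ converges uniformly to a $K$-Lipschitz function $v$ which is infinity-harmonic in $\Omega$ and equal to $f$ outside $\Omega$.
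\end{lem}

\begin{proof}
For $k\le q$, minimality and H\"older's inequality show that the mean of $(1+|Xv_q|^2)^{k/2}$ on $\Omega$ is at most $(1+K^2)^{k/2}$. The Sobolev embedding, for a large fixed $k$, gives a uniformly convergent subsequence. By lower semicontinuity, and letting $k\to\infty$, the limit satisfies $|Xv|\le K$.

Let $\mathcal C=b+a\,d(g_0,\cdot)$, and let $W\Subset\Omega$ with $g_0\notin W$ and $v\le\mathcal C$ on $\partial W$. Suppose that $W'=\{g\in W:v>\mathcal C+2\delta\}$ is nonempty for some $\delta>0$. For large $q$, the set $\{g\in W:v_q>\mathcal C+\delta\}$ contains $W'$ and is relatively compact in $W$. Replacing $v_q$ by $\mathcal C+\delta$ on that set and using minimality, we find
$$
\int_{W'}(1+|Xv_q|^2)^{q/2}\le|W|(1+a^2)^{q/2}.
$$
As before, this gives $|Xv|\le a$ in $W'$. Follow a geodesic from a point of $W'$ to $g_0$. The function $v-\mathcal C$ does not decrease as long as the geodesic stays in $W'$, so the geodesic cannot reach $\partial W'$. This is absurd. The same argument applies to $-v$.
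\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{Central differences}
From now on $\G$ satisfies \eqref{clifford}. The main point is an a priori estimate which does not depend on $q$.

\begin{pro}\label{crucial}
Let $q\ge3$ and let $v$ be a smooth solution of \eqref{qlap} in $B(e,3)$ with oscillation at most $2$. Then $|Xv|+|\partial_tv|\lesssim1$ in $B(e,1)$.
\end{pro}

Let us first deduce \eqref{central}. Suppose that $u$ is infinity-harmonic in $B(e,16)$ with oscillation at most $1$. It is $1$-Lipschitz in $B(e,4)$, and we apply Lemma \ref{approx} in $B(e,3)$ to a $1$-Lipschitz extension. By uniqueness, $v_q\to u$ uniformly in $B(e,3)$ along a sequence. If $|g|<1/2$ and $w=(0,t)$ satisfies $|w|\le1/2$, the segment from $g$ to $gw$ stays in $B(e,1)$. Proposition \ref{crucial} then gives
$$
|u(gw)-u(g)|\lesssim|t|\lesssim|w|^2 .
$$
By left translations, dilations and multiplication by constants, \eqref{central} follows for $|w|\le R/64$. For larger $|w|$ it is trivial.

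We now prove Proposition \ref{crucial}, by Bernstein's method. The obstacle is that, as $q\to\infty$, the equation diffuses only along the gradient lines of $v$, and an ordinary cutoff produces errors which cannot be absorbed. However, where $\partial_tv$ is large, the gradient lines behave like the trajectories of a charged particle in a strong magnetic field. We borrow from that theory the notion of \emph{guiding centre} \cite{northrop}: we evaluate the cutoff at the centre around which the gradient line winds, and not at the point itself. Right-invariant derivatives, which were used for gradient bounds in \cite{garofalo}, give an equation for that centre.

\subsection{The linearized operator}
We write
$$
p=Xv,\quad\widetilde p=\widetilde Xv,\quad\la=\partial_tv,\quad H=\tfrac12|p|^2,\quad V=\sum_ip_iX_i,
$$
and we set $\eta=1/(q-2)\le1$ and $\kappa=\eta(1+|p|^2)$. Equation \eqref{qlap} becomes
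\begin{equation}\label{eq}
VH+\kappa\Delta v=0 .
\end{equation}
It is invariant under left translations and under $v\mapsto\rho^{-1}v\circ\delta_\rho$. Its linearization at $v$ is
$$
L\varphi=V(V\varphi)+\kappa\Delta\varphi+\langle XH,X\varphi\rangle+2\eta(\Delta v)V\varphi .
$$
Note that $L\varphi\le0$ at an interior maximum of $\varphi$. Set $E_0=V$ and $E_i=\sqrt\kappa X_i$ for $1\le i\le m$. For scalar or vector-valued $\varphi$, let $\Gamma(\varphi)=\sum_j|E_j\varphi|^2$. The chain rule reads
$$
LF(\varphi)=F'(\varphi)L\varphi+\sum_jF''(\varphi)(E_j\varphi,E_j\varphi).
$$

Right-invariant fields commute with the $X_i$, so differentiating \eqref{eq} gives
\begin{equation}\label{killing}
L\la=0\quad\hbox{and}\quad L\widetilde p=0,\qquad\hbox{where }\ \widetilde p=p-J_\la x .
\end{equation}
Since $[X_i,X_j]v=\langle J_\la e_i,e_j\rangle$, we have
\begin{equation}\label{lorentz}
Vp=XH+J_\la p\qquad\hbox{and}\qquad|\la|\lesssim|X^2v| .
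\end{equation}
Using also $Vv=2H$, $Vx=p$ and $X_it=\frac12[x,e_i]$, we compute
\begin{equation}\label{coordinates}
Lv=-2\eta\Delta v,\qquad Lx=2XH+J_\la p+2\eta(\Delta v)p,\qquad Lt=\tfrac12[x,Lx].
\end{equation}
The basic positive quantity is
$$
A=|XH|^2+\kappa|X^2v|^2 .
$$
By \eqref{lorentz} and \eqref{coordinates},
\begin{equation}\label{useA}
\kappa|\la|^2\lesssim\kappa|\la||X^2v|\lesssim A,\qquad|Lv|\lesssim\frac{A^{1/2}}{1+|p|}\,.
\end{equation}

Applying $V$ to \eqref{eq} gives $V(VH)+2\eta(\Delta v)VH=-\kappa V\Delta v$. Hence $LH=|XH|^2+\kappa(\Delta H-V\Delta v)$. The commutators being central,
$$
\Delta H-V\Delta v=|X^2v|^2+2\sum_{i,j}p_jX_i[X_i,X_j]v ,
$$
and therefore
\begin{equation}\label{bochner}
LH\ge A-C\kappa|p||X\la| .
\end{equation}
Since $L|\la|^2=2\Gamma(\la)\ge2\kappa|X\la|^2$, it follows that for each fixed $\theta>0$
\begin{equation}\label{bochner2}
L(H+\theta|\la|^2)\ge A-C_\theta\kappa|p|^2 .
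\end{equation}

Finally we fix a smooth function $\chi$, with values in $[0,1]$, which vanishes at $e$ and equals $1$ outside $B(e,1/4)$. We have $L\chi=\sum p_ip_jX_iX_j\chi+\kappa\Delta\chi+\langle Lx,X\chi\rangle$. Thus $\chi$ and its left translates satisfy
\begin{equation}\label{cutoff}
|L\chi|\lesssim1+|p|^2+|\la||p|+A^{1/2}.
\end{equation}

\subsection{The guiding centre}
On the set where $\la\ne0$ we write $J=J_\la$ and $r=J^{-1}p$. The guiding centre of $g=(x,t)$ is the point
$$
\gamma(g)=g\cdot(-r,0)=(c,s),\qquad c=x-r,\quad s=t+\tfrac12[x,c].
$$
It satisfies
\begin{equation}\label{radius}
d(g,\gamma(g))=|r|\lesssim|p|/|\la| .
\end{equation}
We regard $\gamma$ as a map into $\R^{m+n}$, and we set
$$
N=\frac{\Gamma(\la)}{|\la|^2},\qquad D=A+|p|^2N+\Gamma(v),\qquad\hbox{where }\ \Gamma(v)=|p|^4+\kappa|p|^2 .
$$

\begin{lem}\label{centre}
At points where $|x|\le1$ and $\la\neq0$,
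$$
\Gamma(\gamma)\lesssim\frac D{|\la|^2}\qquad\hbox{and}\qquad|L\gamma|\lesssim\frac{(ND)^{1/2}}{|\la|}+\frac D{|\la|^2}\,.
$$
\end{lem}

\begin{proof}
We begin with $c$. Differentiating its definition gives
$$
E_jc=E_jx-J^{-1}E_jp+J^{-1}J_{E_j\la}r .
$$
For $j=0$ the term $Vx=p$ cancels, by \eqref{lorentz}. We obtain
\begin{equation}\label{Vc}
Vc=-J^{-1}XH+O\Big(\frac{|p||V\la|}{|\la|^2}\Big),\qquad|Xc|\lesssim\frac{|X^2v|}{|\la|}+\frac{|p||X\la|}{|\la|^2},
\end{equation}
where we used $1\lesssim|X^2v|/|\la|$. Hence $\Gamma(c)\lesssim D/|\la|^2$. Next, $J_\la c=-\widetilde p$, so \eqref{killing} gives
$$
J\,Lc=-2\sum_jJ_{E_j\la}E_jc .
$$
It follows that $|Lc|\lesssim(ND)^{1/2}/|\la|$.

We turn to $s$. We have $E_js=\frac12[r,E_jx]+\frac12[x,E_jc]$, whence
$$
\Gamma(s)\lesssim\Gamma(v)/|\la|^2+\Gamma(c)\lesssim D/|\la|^2 .
$$
By \eqref{coordinates},
\begin{align*}
Ls&=\tfrac12[r,Lx]+\sum_j[E_jx,E_jc]+\tfrac12[x,Lc]\\
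&=\tfrac12[r,Jp]+[r,XH]+[p,Vc]+\eta(\Delta v)[r,p]+\kappa\sum_i[e_i,X_ic]+\tfrac12[x,Lc].
\end{align*}
Inserting \eqref{Vc}, we get
$$
Ls=\tfrac12[r,Jp]+\big([r,XH]-[p,J^{-1}XH]\big)+\mathcal R,
$$
where, by \eqref{useA},
$$
|\mathcal R|\lesssim\frac{|p|^2|V\la|+\kappa|p||X\la|}{|\la|^2}+\frac{\kappa|X^2v|}{|\la|}+|Lc|\lesssim\frac{(ND)^{1/2}}{|\la|}+\frac A{|\la|^2}\,.
$$
For the two remaining terms we use the identity in \eqref{clifford}. Let $\omega\in\R^n$ be a unit vector and let $k=2\langle\omega,\la\rangle/|\la|^2$. By skew-symmetry,
$$
\langle\omega,[r,Jp]\rangle=\langle J_\omega J^{-1}p,Jp\rangle=k\langle p,Jp\rangle+\langle J_\omega p,p\rangle=0 .
$$
Moreover, by \eqref{eq},
$$
\big\langle\omega,[r,XH]-[p,J^{-1}XH]\big\rangle=\big\langle(J_\omega J^{-1}+J^{-1}J_\omega)p,XH\big\rangle=k\,VH=-k\kappa\Delta v ,
$$
which is $O(A/|\la|^2)$ by \eqref{useA}. The lemma follows.
\end{proof}

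We can now bound the central derivatives by the horizontal ones.

\begin{lem}\label{vertical}
Let $v$ be a smooth solution of \eqref{qlap} near $\overline B(g,\rho)$, with $|Xv|\le P$ on that ball. Then $|\partial_tv(g)|\lesssim P/\rho$.
\end{lem}

\begin{proof}
We may assume that $g=e$, $\rho=1$ and $v(e)=0$. Integrating along admissible paths gives $|v|\le P$ on the ball. Let $\zeta\in C_c^\infty(B(e,1/2))$ take values in $[0,1]$ and equal $1$ on $B(e,1/4)$. For constants $K_1,K_2$ to be chosen, consider
$$
\Phi=|\la|^2\zeta(\gamma)^2+K_1H+K_2v^2 .
$$
The first term extends continuously by zero to the set $\{\la=0\}$. Let $g_*$ be a maximum point of $\Phi$ on $\overline B(e,1)$. We claim that, for a constant $K_3\geq 1$,
\begin{equation}\label{claim}
|\la|\zeta(\gamma)\le K_3P\quad\hbox{at }g_* .
\end{equation}
If $|g_*|=1$ and the left-hand side is not zero, then $d(g_*,\gamma(g_*))\ge1/2$, and \eqref{claim} follows from \eqref{radius}.

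Suppose now that $g_*$ is an interior point at which \eqref{claim} fails. Then $|\la|>P$ there, and $\Phi$ is smooth near $g_*$. We write $\zeta$ for $\zeta(\gamma)$. By the chain rule, \eqref{killing} and Lemma \ref{centre},
\begin{align*}
L(|\la|^2\zeta^2)&\ge2\zeta^2|\la|^2N-C|\la|^2\big(\zeta N^{1/2}\Gamma(\gamma)^{1/2}+\Gamma(\gamma)+\zeta|L\gamma|\big)\\
&\ge2\zeta^2|\la|^2N-C\zeta|\la|(ND)^{1/2}-CD\\
&\ge\zeta^2|\la|^2N-C_1\big(A+|p|^2N+\Gamma(v)\big).
\end{align*}
By \eqref{useA} we have $\kappa|p||X\la|\lesssim|p|(AN)^{1/2}$, and also $|v||Lv|\lesssim\kappa|\la||X^2v|\lesssim A$. With \eqref{bochner}, this gives
$$
LH\ge\tfrac12A-C_2|p|^2N,\qquad L(v^2)\ge2\Gamma(v)-C_3A .
$$
Choose $K_2=C_1$ and $K_1=2(1+C_1+K_2C_3)$. Then
$$
L\Phi\ge A+\big(\zeta^2|\la|^2-(C_1+K_1C_2)P^2\big)N\quad\hbox{at }g_* .
$$
If $K_3^2\ge C_1+K_1C_2$, the right-hand side is at least $A$, which is positive by \eqref{useA}. This is impossible at a maximum, so \eqref{claim} holds.

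It follows that $\Phi(e)\le\Phi(g_*)\lesssim P^2$. Assume $\la(e)\ne0$. If $|\gamma(e)|<1/4$, then $|\la(e)|^2\le\Phi(e)\lesssim P^2$. Otherwise $|\la(e)|\lesssim P$ by \eqref{radius}.
\end{proof}

\subsection{The horizontal gradient}
It remains to bound $Xv$. We first show that if $|Xv(g)|=P$ and $|Xv|\le2P$ on $\overline B(g,\rho)\subset B(e,3)$, then
\begin{equation}\label{horizontal}
P\lesssim1+\rho^{-1}\osc_{B(g,\rho)}v .
\end{equation}
We may assume that $g=e$, $\rho=1$, $v(e)=0$ and $P\ge1$. Let $M>0$ denote the oscillation. Lemma \ref{vertical} gives $|\la|\le C_0P$ on $\overline B(e,1/2)$. On that ball consider
$$
\Psi=H+\frac{|\la|^2}{8C_0^2}+\frac{P^2v^2}{8M^2}-3P^2\chi .
$$
This function is negative on the boundary, and $\Psi(e)\ge P^2/2$. So it has an interior maximum, at which $H\ge P^2/4$. There $\kappa\lesssim P^2$, and \eqref{bochner2}, \eqref{cutoff} and \eqref{useA} yield
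$$
0\ge L\Psi\ge A+\frac{P^6}{16M^2}-CP^4-C\Big(P^2+\frac PM\Big)A^{1/2}.
$$
By Young's inequality, $P^6\lesssim M^2P^4+P^2$. This proves \eqref{horizontal}.

Now let $g$ maximize $(2-|g|)|Xv(g)|$ on $\overline B(e,2)$. We may assume that the maximum is positive. Then \eqref{horizontal} applies with $\rho=(2-|g|)/2$, and shows that the maximum is $\lesssim1$. Thus $|Xv|\lesssim1$ on $\overline B(e,3/2)$, and Lemma \ref{vertical} gives $|\partial_tv|\lesssim1$ on $B(e,1)$. The proof of Proposition \ref{crucial} is complete. \qed

\subsection{Differentiability at every point}
With Proposition \ref{crucial} available, we can adapt the Euclidean argument of \cite{evanssmart}. We take $u$ and $v_q$ as in the deduction of \eqref{central}, we assume $u(e)=0$, and we prove differentiability at $e$. A \emph{blow-up} is a locally uniform limit of $\rho^{-1}u\circ\delta_\rho$ along a sequence $\rho\to0$. By Ascoli's theorem, it is enough to show that all blow-ups are equal to one linear function of $x$.

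By \eqref{cone}, the quotient $(u^+_r(g)-u(g))/r$ decreases to a limit $\sigma(g)$ as $r\downarrow0$. The function $\sigma$ is therefore upper semicontinuous. Integrating along geodesics, we see that the Lipschitz constant of $u$ on $B(e,r)$ tends to $\sigma_0=\sigma(e)$ as $r\to0$. The same reasoning applies to $-u$, and gives the same number $\sigma_0$.

By \eqref{central}, a blow-up is a function $h$ of $x$ alone. By the preceding paragraph it is $\sigma_0$-Lipschitz, and its extreme values on $\{|x|\le R\}$ are $\pm\sigma_0R$ for every $R$. If $\sigma_0>0$, a maximum point and a minimum point, for any two radii, must lie on opposite rays. So there is a unit vector $\nu$ such that $h(\ell\nu)=\sigma_0\ell$ for all $\ell\in\R$. Letting $\ell\to\pm\infty$ in $|h(x)-\sigma_0\ell|\le\sigma_0|x-\ell\nu|$ gives $h(x)=\sigma_0\langle\nu,x\rangle$. Thus every blow-up is linear.

Let $\langle a,x\rangle$ be a blow-up, so that $|a|\le1$, and let $0<\mu<1$. For a suitable small $\rho$ and all large $q$ in our sequence, the function $v=\rho^{-1}v_q\circ\delta_\rho$ satisfies on $B(e,2)$
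$$
|v-\langle a,x\rangle|\le\mu,\qquad|\la|\le\mu,\qquad|p|\lesssim1 .
$$
Set $Q=|p|^2-\langle a,p\rangle=V(v-\langle a,x\rangle)$. Given $g_0\in B(e,1)$, consider on $\overline B(g_0,1/2)$ the function
$$
\Psi=2H+|\la|^2-\langle a,\widetilde p\rangle+\mu^{-1}(v-\langle a,x\rangle)^2-K\chi(g_0^{-1}\,\cdot).
$$
It equals $Q-K\chi(g_0^{-1}\,\cdot)+O(\mu)$, so it has an interior maximum if $K$ is a large constant. At that point, \eqref{killing}, \eqref{coordinates}, \eqref{bochner2} and \eqref{cutoff} give
$$
0\ge L\Psi\ge2A+2\mu^{-1}Q^2-C(1+A^{1/2}).
$$
Hence $|Q|\lesssim\mu^{1/2}$ at the maximum point, and consequently $Q(g_0)\le C\mu^{1/2}$.

We have shown that on $B(e,\rho)$ the gradient $Xv_q$ takes its values in the closed convex set
$$
\{\xi\in\R^m:|\xi|^2-\langle a,\xi\rangle\le C\mu^{1/2}\}.
$$
This property passes to weak limits. It therefore holds for $Xu$, and then for the gradient $b$ of any other blow-up. Letting $\mu\to0$ gives $|b|^2\le\langle a,b\rangle$. Exchanging $a$ and $b$ and adding, we get $|a-b|^2\le0$. Theorem \ref{main} is proved. \qed

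\section{Proof of Theorem \ref{mainholder}}\label{proofholder}

In both cases we show that, at scale $\rho$, the function $u$ is within $C\rho^{1+1/10}$ of a solution on a simpler space. We then use the regularity of that solution at a slightly smaller scale.

\subsection{The case of groups}
Let $u$ be infinity-harmonic in $B(e,16)$, with oscillation at most $1$ and $u(e)=0$. For small $\rho$ we set
$$
\eps=\rho^{1/10},\qquad U=\rho^{-1}u\circ\delta_\rho,\qquad\Omega=\{(x,t):|x|<1,\ |t|<\eps^{-5}\}.
$$
The set $\delta_\rho\Omega$ lies in $B(e,C\rho^{3/4})$. So $U$ is $1$-Lipschitz near $\overline\Omega$, and $|\partial_tU|\lesssim\rho$ there by Theorem \ref{main}. The function $f(x)=U(x,0)$ therefore has Euclidean Lipschitz constant $\lesssim1$ on the unit ball, and
$$
|U(x,t)-f(x)|\le C\eps^5\quad\hbox{on }\overline\Omega .
$$

Let $h$ be the infinity-harmonic function in the unit ball of $\R^m$ with boundary values $f$. Its Lipschitz constant does not exceed that of $f$. The projection $(x,t)\mapsto x$ maps each ball of $\G$ onto a Euclidean ball of the same radius. Hence $h$, seen as a function on $\Omega$, satisfies \eqref{convex}.

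Both $U$ and $h$ are $K$-Lipschitz and bounded by $K$, for some $K\lesssim1$, and every point of $\Omega$ is within distance $1$ of $\partial\Omega$. On $\partial\Omega$ we have
$$
|U-h|\le\psi,\qquad\hbox{where }\ \psi(x,t)=C\eps^5+2K\eps^5|t| .
$$
Since $|x|\le1$, the function $\psi$ changes by $O(\eps^6)$ over a distance $\eps$. For small $\rho$, Lemma \ref{stability} applies with $d'=d$ and gives
\begin{equation}\label{close}
|U-h|\lesssim\rho^{1/10}\quad\hbox{on }B(e,1/2).
\end{equation}

Take $\theta=\rho^{1/20}$. By Theorem \ref{euclid} and \eqref{close}, on $B(e,\theta)$ the function $U$ is within $C(\theta^{1+\alpha_m}+\theta^2)$ of an affine function of $x$. Put $r=\rho\theta=\theta^{21}$ and undo the scaling. The error becomes $Cr\theta^{\alpha_m}=Cr^{1+\alpha}$. The argument applies around any point $g\in B(e,8)$, so for all small $r$
\begin{equation}\label{campanato}
\inf_{a,b}\ \sup_{|w|\le r}\big|u(gw)-b-\langle a,x(w)\rangle\big|\lesssim r^{1+\alpha}.
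\end{equation}

We conclude by Campanato's argument. Optimal slopes in \eqref{campanato} at scales $r$ and $r/2$ differ by $O(r^\alpha)$. They converge to a vector $a(g)$ with $|a(g)|\lesssim1$, and
\begin{equation}\label{taylor}
\big|u(gw)-u(g)-\langle a(g),x(w)\rangle\big|\lesssim|w|^{1+\alpha}.
\end{equation}
In particular $a(g)=Xu(g)$. Let $d(g,g')=r$ be small and let $g''=g'\exp(rX_i)$. We evaluate $u(g'')-u(g')$ using \eqref{taylor} first at $g'$ and then at $g$. This gives
$$
ra_i(g')=ra_i(g)+O(r^{1+\alpha}),
$$
which is the H\"older estimate for nearby points. For distant points it follows from the bound on $Xu$. Translations and dilations give the first part of the theorem.

\subsection{The case of contact manifolds}
We work near a point, and constants may now depend on the manifold and on the local oscillation of $u$. Let $T$ be a vector field transverse to the distribution. Around a variable base point $y$ we use the chart
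$$
\Theta_y(x,t)=\exp\Big(\sum_ix_iX_i+tT\Big)y .
$$
Let $\G_y$ be the Heisenberg group whose bracket is defined by $[X_i,X_j](y)=[e_i,e_j]T(y)$ modulo the distribution, and let $d_y$ be its distance. By the contact condition, \eqref{clifford} holds with $\Lambda$ locally bounded in $y$.

We recall the nilpotent approximation \cite{bellaiche}. The pull-backs of the fields $\rho X_i$ by $\Theta_y\circ\delta_\rho$ differ from the left-invariant fields of $\G_y$ by $O(\rho)$. This holds in every $C^k$ norm on compact sets, locally uniformly in $y$. If $d_{y,\rho}$ denotes the pull-back of $d/\rho$, it follows that on compact sets
\begin{equation}\label{distances}
|d_{y,\rho}-d_y|\lesssim\rho^{1/2}.
\end{equation}
Indeed, by Gronwall's lemma, paths with the same origin and the same bounded controls for the two systems end at Euclidean distance $O(\rho)$. Both distances are uniformly bounded by a constant times the square root of the Euclidean one, which gives \eqref{distances}.

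The function $U=\rho^{-1}(u\circ\Theta_y\circ\delta_\rho-u(y))$ is infinity-harmonic and $K$-Lipschitz for $d_{y,\rho}$, with $K\lesssim1$. Let $\Omega$ be the unit ball of $\G_y$, and set
$$
f(g)=\inf_{g'\in\overline\Omega}\big(U(g')+Kd_y(g,g')\big).
$$
Then $f$ is $K$-Lipschitz for $d_y$, and $|f-U|\lesssim\rho^{1/2}$ on $\overline\Omega$ by \eqref{distances}. Lemma \ref{approx} provides a $K$-Lipschitz function $h$ which is infinity-harmonic in $\Omega$ for $d_y$ and equals $f$ on $\partial\Omega$. We apply Lemma \ref{stability} with $\eps^5=C\rho^{1/2}$ and with the constant function $\psi=C\rho^{1/2}$. This gives \eqref{close} again.

By the first part of the theorem, $h$ satisfies \eqref{taylor} at $e$. The same choice of $\theta$ then yields \eqref{campanato} and \eqref{taylor} for $u$, with $\Theta_y(w)$ in place of $gw$ and $\alpha/21$ in place of $\alpha$. Finally, if $d(y,y')=r$, the $x$-coordinates of $\exp(rX_i)y'$ and of $y'$ in the chart $\Theta_y$ differ by $re_i+O(r^2)$. So the last step of the previous case applies as well, and Theorem \ref{mainholder} is proved. \qed

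\section{A singular solution on the Engel group}\label{engel}

\subsection{A criterion}
Let $u$ be $1$-Lipschitz on a Carnot group. We call a path $\ell:\R\to\G$ \emph{calibrated} if it is admissible, has unit speed, and satisfies $u(\ell(s))=u(\ell(0))+s$ for all $s$.

\begin{lem}\label{calibrated}
If every point lies on a calibrated path, then $u$ is infinity-harmonic.
\end{lem}

\begin{proof}
Suppose that comparison with a cone $\mathcal C=b+a\,d(g_0,\cdot)$ fails. There is then a nonempty bounded open set $W$, not containing $g_0$, with $u>\mathcal C$ in $W$ and $u=\mathcal C$ on $\partial W$. Start from a point of $W$. If $a\ge1$, follow a geodesic to $g_0$. If $a<1$, follow a calibrated path forwards. In both cases the path leaves $W$, while $u-\mathcal C$ does not decrease along it. This is a contradiction. For $-u$ one reverses the calibrated paths.
\end{proof}

\subsection{Construction of the solution}
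We realize the Engel group as $\R^4$, with coordinates $(x,y,z,t)$ of weights $1,1,2,3$ and with the orthonormal frame
$$
X_1=\partial_x+y\,\partial_z+y^2\partial_t,\qquad X_2=\partial_y .
$$
Define
\begin{equation}\label{example}
u=x+\varphi(y,t),\qquad\hbox{where }\ \varphi^3+3y^2\varphi+6t=0 .
\end{equation}
The cubic is strictly increasing in $\varphi$, so $\varphi$ is well defined and continuous. The function $u$ is homogeneous of degree one.

Let us check that $u$ is $1$-Lipschitz. For $\delta>0$, let $\varphi_\delta$ be the real root of $\varphi^3+3(y^2+\delta)\varphi+6t=0$. The function $u_\delta=x+\varphi_\delta$ is smooth. With $S=\varphi_\delta^2+y^2+\delta$, implicit differentiation gives
$$
X_1u_\delta=1-\frac{2y^2}S,\qquad X_2u_\delta=-\frac{2y\varphi_\delta}S,\qquad|Xu_\delta|^2=1-\frac{4\delta y^2}{S^2}\le1 .
$$
Since $u_\delta\to u$ pointwise as $\delta\to0$, the claim follows.

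Outside the plane $\Sigma=\{y=t=0\}=\{\varphi^2+y^2=0\}$, the function $u$ is smooth and
\begin{equation}\label{gradient}
Xu=\frac{(\varphi^2-y^2,\,-2y\varphi)}{\varphi^2+y^2},\qquad|Xu|=1 .
\end{equation}
Along an integral curve of $(X_1u)X_1+(X_2u)X_2$ we have $\dot u=1$, and hence
$$
\dot\varphi=1-X_1u=\frac{2y^2}{\varphi^2+y^2},\qquad\dot y=-\frac{2y\varphi}{\varphi^2+y^2}\,.
$$
So $\varphi^2+y^2$ is constant along the curve. The curve thus stays in a closed set disjoint from $\Sigma$. Having unit speed, it is defined for all times and is calibrated. Through a point of $\Sigma$, the integral curve of $X_1$ stays in $\Sigma$, where $u=x$, so it is calibrated too. By Lemma \ref{calibrated}, $u$ is infinity-harmonic.

The calibrated paths with $y\neq0$ are lifts of Euler's soliton elastica, which are known to be globally minimizing \cite{ardentov}. Formula \eqref{example} assembles a family of them, together with straight lines, into a single solution.

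On the centre we have $u(0,0,0,t)=-(6t)^{1/3}$, while $|(0,0,0,t)|$ is a constant times $|t|^{1/3}$. So $u$ is not differentiable at $e$, and its central differences are no smaller than the Lipschitz bound requires. By \eqref{gradient}, $Xu=(1,0)$ on $\{y=0,\ t\ne0\}$ and $Xu=(-1,0)$ on $\{t=0,\ y\ne0\}$. Hence $Xu$ has no limit at $e$.

\subsection{Proof of Theorem \ref{mainengel} and Corollary \ref{ranktwo}}
Let $\pi$ be a graded homomorphism from $\G$ onto the Engel group. The orthogonal complement of the kernel of $d\pi$ in $V_1$ is a plane. Choose an orthonormal basis $Y_1,Y_2$ of this plane such that $d\pi(Y_1)$ is a multiple of the Engel field $X_1$. The pair $d\pi(Y_1),d\pi(Y_2)$ satisfies the same bracket relations as $X_1,X_2$. After composing $\pi$ with a graded automorphism, we may therefore assume that $d\pi(Y_i)=X_i$.

Then $\pi$ is $1$-Lipschitz, and admissible paths lift, through any point of a fibre, to admissible paths with the same speed. Lemma \ref{calibrated} applies to $u\circ\pi$, with $u$ given by \eqref{example}. This function is homogeneous of degree one and does not vanish on $\exp V_3$, so it is not differentiable at $e$. Its derivative along $Y_1$ takes the values $1$ and $-1$ at points of smoothness arbitrarily close to $e$. This proves Theorem \ref{mainengel}.

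Finally let $m=2$. If the step is at most two, $\G$ is the plane or the first Heisenberg group, and we apply \cite{evanssavin} or Theorem \ref{mainholder}. Otherwise, the quotient of $\G$ by the layers of order at least four and by a hyperplane of $V_3$ is the Engel group, and Theorem \ref{mainengel} applies. Corollary \ref{ranktwo} follows. \qed

\end{document}
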